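\documentclass[reqno,oneside,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern,geometry,amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,linkcolor=purple,citecolor=teal]{hyperref}
\usepackage{xcolor}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\cir}{circ}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\TS}{TS}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\title{Cycles of linear length in vertex-transitive graphs}
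\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every connected vertex-transitive graph on $n\ge 3$ vertices, and in particular every connected Cayley graph of a group of order $n$, contains a cycle of length at least $cn$, where $c>0$ is an absolute constant. The best previous bound towards the Lov\'asz conjecture was $n^{1-o(1)}$. When the degree or the girth tends to infinity, we obtain a cycle of length $(1-o(1))n$. Both results follow from a local-to-global principle: in a vertex-transitive graph of diameter $o(n)$, the vertices of any $o(n)$ disjoint paths lie on a single cycle, with $o(n)$ exceptions.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma$ be a finite connected graph on $n\ge 3$ vertices, and suppose that it is \textit{vertex-transitive}, that is, any vertex can be sent to any other one by an automorphism. The main examples are the Cayley graphs of finite groups. The length of a longest cycle of $\Gamma$ is called its \textit{circumference} and is denoted by $\cir(\Gamma)$. When $\cir(\Gamma)=n$, the graph is \textit{Hamiltonian}.

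Not every such graph is Hamiltonian: the Petersen graph has $10$ vertices and circumference $9$. However, only four examples of this kind are known, and none of them is a Cayley graph. The Lov\'asz conjecture \cite{Lovasz} predicts that every finite connected vertex-transitive graph has a Hamiltonian path, and its version for Cayley graphs \cite{Rapaport} predicts a Hamiltonian cycle. In the opposite direction, Babai \cite{BabaiHandbook} conjectured that for some $\varepsilon>0$ there are infinitely many connected vertex-transitive graphs with $\cir(\Gamma)\le(1-\varepsilon)n$. It has not been known whether some cycle always visits a fixed positive proportion of the vertices.

If vertices may be repeated, one is led instead to the Traveling Salesperson Problem (TSP). On Cayley graphs this problem determines the word metric of lamplighter groups \cite{Parry}. Silva \cite{Silva} showed that dead ends in these groups are closely tied to the near-Hamiltonicity of the base graph, and he obtained nearly Hamiltonian Cayley graphs by enlarging the generating set or by assuming that the group is abelian. In this article we ask how close to Hamiltonian a finite Cayley graph must be when neither the group nor the generating set can be chosen.

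\subsection{Main results}

Our first result is that the circumference is always linear.

\begin{thmx}[\;=\;Theorem \ref{thm: linear}]\label{A}
There is a constant $c>0$ such that every connected vertex-transitive graph on $n\ge 3$ vertices contains a cycle of length at least $cn$.
\end{thmx}

The constant is independent of the degree. The proof is elementary and effective, although the value of $c$ that it gives is very small. As soon as the degree or the girth is large, we obtain a constant close to $1$.

\begin{thmx}[\;=\;Theorem \ref{thm: almost spanning}]\label{B}
There is a constant $\kappa'$ such that every connected vertex-transitive graph $\Gamma$ on $n\ge3$ vertices, of degree $d$ and girth $g$, satisfies
\[
\cir(\Gamma)\ge\big(1-\kappa'\max\{d,g\}^{-1/120}\big)\,n.
\]
\end{thmx}

No relation between $n$ and $d$ or $g$ is required. In particular, Theorem \ref{B} applies to cubic graphs whose girth grows arbitrarily slowly. It also shows that a family of graphs as in Babai's conjecture must have both bounded degree and bounded girth.

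The two theorems are deduced from the following one, which says that it is enough to find many disjoint paths of large constant length.

\begin{thmx}[\;=\;Theorem \ref{thm: patching}]\label{C}
There is a constant $\kappa$ with the following property. Let $\Gamma$ be a connected vertex-transitive graph on $n\ge 3$ vertices, of diameter $\Delta$, and consider $k$ disjoint paths in $\Gamma$. Then some cycle of $\Gamma$ contains all but at most
\[
\kappa\, n\left(\frac{k+\Delta}{n}\right)^{1/40}
\]
of the vertices of these paths.
\end{thmx}

It follows that a vertex-transitive graph of diameter $o(n)$ has a cycle of length $(1-o(1))n$ if and only if its TSP has a solution of length $(1+o(1))n$ (Corollary \ref{cor: TSP}).

\subsection{Background and ideas of the proofs}

The first general lower bound, of order $\sqrt n$, was proved by Babai in 1979 \cite{Babai79}. The exponent was first improved by DeVos \cite{DeVos}, and then by Groenland, Longbrake, Steiner, Turcotte and Yepremyan \cite{GLSTY}, by Norin, Steiner, Thomass\'e and Wollan \cite{NSTW}, and by Buci\'c, Christoph, Pokrovskiy and Steiner \cite{BCPS}. To our knowledge, the best previous bound is the nearly linear one, $n^{1-o(1)}$, of Li and Methuku \cite{LM}. Hamiltonicity is known for large graphs under additional hypotheses, among which we mention the following.
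\begin{enumerate}
\item Vertex-transitive graphs of linear degree \cite{CHM}.
\item Cayley graphs of degree at least $n^{1-\varepsilon}$, for a small absolute $\varepsilon>0$ \cite{BDMP}.
\item Graphs with sufficiently good expansion \cite{DMMPS,BJ}.
\end{enumerate}

Our starting point is the rotation technique of P\'osa \cite{Posa}. If an end of a path is adjacent to an interior vertex of the path, then one can exchange two edges and obtain a path with the same vertices and a different end. As in \cite{DMMPS}, we rotate in a union of many paths, with the aim of bringing two ends together. P\'osa's argument shows that the set $R$ of reachable ends is large in graphs where small sets expand by a factor of two. A general vertex-transitive graph has no such expansion.

We overcome this by also allowing the end to \textit{retreat} along its path, at the price of the vertices that it abandons. Let $R_t$ be the set of vertices that the end can reach at a price of at most $t$. This set meets the original paths in intervals, and P\'osa's argument bounds the boundary of $R_t$ in terms of the number of these intervals. Our main observation is that an interval cannot remain short for long, because the end can retreat through it on its first visit. Hence there are few intervals for a typical value of $t$. The conclusion, valid in any graph, is that either the paths can be simplified at a small price, or their ends can be separated by small cuts (Proposition \ref{prop: stable}).

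In a vertex-transitive graph such cuts are ruled out by averaging over geodesics, an idea that goes back to Aldous \cite{Aldous}, Babai \cite{Babai91}, and Coulhon and Saloff-Coste \cite{CSC}. We can thus reduce the number of paths repeatedly, and the total price is small as long as balls grow faster than linearly. If the diameter is very large, then growth is linear beyond some scale. In that case we cut the graph into cells, build one cycle in each cell, and glue the cycles together.

The article is organized as follows. Section \ref{sec: prelim} contains the estimates on growth and on cuts. In Section \ref{sec: rotations} we study rotations with retreats in arbitrary graphs, and in Section \ref{sec: patching} we prove Theorem \ref{C}. In Section \ref{sec: long cycles} we construct suitable families of paths and deduce Theorems \ref{A} and \ref{B}.

\section{Preliminaries}\label{sec: prelim}

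\subsection{Graphs}

All graphs are finite and simple. Paths and cycles do not repeat vertices, a single vertex counts as a path, and ``disjoint'' means vertex-disjoint. For a set $X$ of vertices of a graph $H$, we denote by $\partial_HX$ the set of vertices outside $X$ that have a neighbor in $X$. If $H$ is the subgraph induced by a set $\Omega$, we write $\partial_\Omega X$. A set of vertices is \textit{connected} if it induces a connected subgraph.

We use the following classical results.
\begin{enumerate}
\item (Menger, see \cite{Diestel}.) The maximal number of disjoint paths between two sets of vertices equals the minimal size of a set of vertices that meets all paths between them.
\item (Petersen, see \cite{Diestel}.) A regular graph of positive even degree has a $2$-factor, that is, a spanning union of disjoint cycles.
\item (See \cite{LP}.) Suppose that the edges of a bipartite graph have non-negative weights, which add up to at most $1$ at each vertex. Then there is a matching whose size is at least the total weight.
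\item (See \cite[Section 3.5]{GR}.) A connected vertex-transitive graph of even order has a perfect matching.
\end{enumerate}

We write $x\lesssim y$ or $y\gtrsim x$ if $x$ is at most an absolute constant times $y$. Logarithms are natural and radii are integers.

\subsection{Growth of vertex-transitive graphs}

Throughout the article, $\Gamma$ denotes a connected vertex-transitive graph with vertex set $V$, with $n=|V|\ge 3$ and with diameter $\Delta$. Some vertex of $\Gamma$ is not a cut vertex, and hence none is. Any two vertices therefore lie on a common cycle, so that
\begin{equation}\label{eq: diameter}
\cir(\Gamma)\ge 2\Delta.
\end{equation}

We denote by $B(x,r)$ the closed ball of radius $r$ around $x$, and by $b(r)$ its cardinality. For $U\subseteq V$ we put $U^{+r}\coloneqq\bigcup_{x\in U}B(x,r)$. We call
\[
\theta\coloneqq n/\Delta
\]
the \textit{thickness} of $\Gamma$. The next lemma says that balls grow superlinearly until they fill the thickness of the graph. The comparison between three and four disjoint balls in its proof follows an idea of Benjamini, Finucane and Tessera \cite{BFT}.

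\begin{lemma}\label{lem: growth}
We have $b(r)\le 3r\theta$ for all $r\ge1$, and $b(r)\gtrsim\min\{r^{5/4},r\theta\}$ for $1\le r\le\Delta$.
\end{lemma}

\begin{proof}
Fix a geodesic $\gamma=v_0,\ldots,v_\Delta$. The balls of radius $r$ around $v_0,v_{2r+1},v_{4r+2},\ldots$ are disjoint, and there are at least $\Delta/(3r)$ of them. This proves the upper bound.

For the lower bound, put $r_i=(3^i-1)/2$. We claim that if $h\coloneqq 3^i\le\Delta/100$, then
\begin{equation}\label{eq: dichotomy}
b(r_{i+1})\ge 4b(r_i)\qquad\text{or}\qquad b(r_{i+1})\ge \frac{h\theta}{2\cdot 10^{9}}.
\end{equation}
Note that $h=2r_i+1$ and $r_{i+1}=h+r_i$.

Suppose first that some vertex $y$ with $\dist(y,\gamma)\ge h$ has a nearest point $v_j$ on $\gamma$ with $h\le j\le\Delta-h$. By moving $y$ towards $v_j$, we may assume that $\dist(y,\gamma)=\dist(y,v_j)=h$. The balls of radius $r_i$ around $v_{j-h}$, $v_j$, $v_{j+h}$ and $y$ are then disjoint and contained in $B(v_j,r_{i+1})$. This gives the first alternative.

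Suppose now that there is no such vertex. Put $o=v_{\lfloor\Delta/2\rfloor}$ and $\rho=\lfloor\Delta/10\rfloor$. Since $\Delta\ge100$, we have $11\rho\ge\Delta$ and $h\le\lfloor\rho/2\rfloor$. If $y\in B(o,2\rho)$, then its nearest points $v_j$ on $\gamma$ lie in $B(o,4\rho)$, and hence satisfy $h\le j\le\Delta-h$. It follows that $B(o,2\rho)\subseteq\gamma^{+h}$. By cutting $\gamma$ into at most $2\Delta/h$ subpaths with at most $h$ vertices, we get
\[
b(2\rho)\le (2\Delta/h)\,b(r_{i+1}).
\]
By cutting it instead into ten subpaths with at most $\rho+1$ vertices, we see that $B(o,2\rho)$ is covered by ten balls of radius $\rho$. Taking $(j-1)\rho$-neighborhoods gives $b((j+1)\rho)\le10\,b(j\rho)$ for all $j\ge1$. Thus $n=b(11\rho)\le10^9b(2\rho)$, and the second alternative holds.

By induction, \eqref{eq: dichotomy} gives $b(r_i)\ge\min\{4^i,\,3^i\theta/(6\cdot10^9)\}$ whenever $3^i\le\Delta/100$. For $100\le r\le\Delta$, we apply this to the largest $i$ with $3^i\le r/100$, and use that $4\ge3^{5/4}$. For $r<100$ it suffices to note that $b(r)\ge1$.
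\end{proof}

\subsection{Cuts in vertex-transitive graphs}

Given $x\in V$ and $r\ge1$, choose $y\in B(x,r)$ uniformly at random, and then choose uniformly a geodesic $\gamma_{x,r}$ from $x$ to $y$. For $f:V\to\mathbb R$, let $P_rf(x)$ be the average of $f$ over $B(x,r)$. The operator $P_r$ is symmetric.

\begin{lemma}\label{lem: geodesics}
For every $Z\subseteq V$ and $r\ge1$,
\begin{equation}\label{eq: congestion}
\sum_{x\in V}\mathbb P(\gamma_{x,r}\text{ meets }Z)\le 2r|Z|.
\end{equation}
Moreover, if $X\subseteq\Omega\subseteq V$ and $U^{+r}\subseteq\Omega$, then
\begin{equation}\label{eq: Poincare}
\sum_{x\in U}\big|\one_X(x)-P_r\one_X(x)\big|\le 2r\,|\partial_\Omega X|.
\end{equation}
\end{lemma}

\begin{proof}
By transitivity, $\sum_x\mathbb P(z\in\gamma_{x,r})$ does not depend on $z$. Its sum over all $z$ is at most $(r+1)n$, so it is at most $r+1\le 2r$. This proves \eqref{eq: congestion}. The term of \eqref{eq: Poincare} indexed by $x$ is the probability that exactly one end of $\gamma_{x,r}$ belongs to $X$. In that event the geodesic, which lies in $\Omega$, meets $\partial_\Omega X$. Hence \eqref{eq: Poincare} follows from \eqref{eq: congestion}.
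\end{proof}

Let $E_1,\ldots,E_m$ be disjoint sets of vertices and let $I\subseteq\{1,\ldots,m\}$. We say that a set $X$ \textit{selects} $I$ if $E_i\subseteq X$ for all $i\in I$ and $E_i\cap X=\varnothing$ for all $i\notin I$. When $m$ is large, a random $I$ cannot be selected by a set with small boundary.

\begin{lemma}\label{lem: many terminals}
Let $r\ge 1$ and $U^{+r}\subseteq\Omega$, and let $E_1,\ldots,E_m\subseteq U$ be disjoint sets of size $s$. If $m\,b(r)\ge4|\Omega|$, then there is $I\subseteq\{1,\ldots,m\}$ such that every $X\subseteq\Omega$ that selects $I$ satisfies
\[
|\partial_\Omega X|\ge\frac{ms}{8r}.
\]
\end{lemma}

\begin{proof}
Let $f=\sum_i\varepsilon_i\one_{E_i}$, where the $\varepsilon_i$ are independent uniform signs. The function $P_r\one_{E_i}$ has sum $s$ and takes values in $[0,s/b(r)]$, so that
\[
\mathbb E\,\|P_rf\|_2^2=\sum_i\|P_r\one_{E_i}\|_2^2\le \frac{ms^2}{b(r)}.
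\]
Since $P_rf$ is supported on $\Omega$, the Cauchy--Schwarz inequality gives a choice of signs with $\|P_rf\|_1\le(|\Omega|ms^2/b(r))^{1/2}\le ms/2$. Put $I=\{i\mid\varepsilon_i=1\}$. If $X$ selects $I$ and $\varphi=\one_X-\frac12$, then
\[
\sum_{x\in U}|\one_X(x)-P_r\one_X(x)|\ \ge\ \langle f,\varphi-P_r\varphi\rangle\ =\ \frac{ms}2-\langle P_rf,\varphi\rangle\ \ge\ \frac{ms}4.
\]
We conclude by \eqref{eq: Poincare}.
\end{proof}

When there are only two sets to separate, we use connectedness instead.

\begin{lemma}\label{lem: two terminals}
Let $r\ge1$, let $U$ be connected, and let $U^{+4r}\subseteq\Omega$. If $X\subseteq\Omega$ satisfies $|U\cap X|\ge s$ and $|U\setminus X|\ge s$, then
\[
|\partial_\Omega X|\ge\frac1{24r}\min\left\{s,\frac{b(r)^2}{b(3r)}\right\}.
\]
\end{lemma}

\begin{proof}
Put $f=P_r\one_X$. If $f\le\frac12$ on all of $U\cap X$, or $f\ge\frac12$ on all of $U\setminus X$, then \eqref{eq: Poincare} gives $|\partial_\Omega X|\ge s/(4r)$. Otherwise, since $U$ is connected, there are adjacent $x,x'\in U$ with $f(x)\ge\frac12\ge f(x')$. The sets $A=B(x,r)\cap X$ and $A'=B(x',r)\setminus X$ both have at least $b(r)/2$ elements, and $A'\subseteq B(y,3r)\subseteq\Omega$ for all $y\in A$. Applying \eqref{eq: Poincare} to the set $A$ and the radius $3r$, we get
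\[
\frac{b(r)}2\cdot\frac{b(r)}{2b(3r)}\le 6r\,|\partial_\Omega X|.\qedhere
\]
\end{proof}

\section{Rotations with retreats}\label{sec: rotations}

This section does not use transitivity. We fix an arbitrary graph $H$ and a set $W$ of \textit{marked} vertices. For a subgraph $Y$ of $H$, we denote by $\|Y\|$ its number of marked vertices. We show that small cuts are the only obstruction to merging paths and cycles while losing few marked vertices.

\subsection{Stable systems}

\begin{definition}
A \textit{system} is a subgraph $F$ of $H$, possibly empty, whose components are paths and cycles. If it consists of $p$ paths and $q$ cycles, its \textit{weight} is $\wt(F)\coloneqq3p+2q$. Given an integer $s\ge1$, we say that $F$ is \textit{$s$-stable} if there is no system $F'$ in $H$ with
\[
\wt(F')<\wt(F)\qquad\text{and}\qquad\|F'\|\ge\|F\|-4s.
\]
\end{definition}

The weight decreases when a path is closed into a cycle, and also when any two components are replaced by one path. A system of weight less than $3$ is empty or is a single cycle.

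\begin{example}
Let $H$ be the tree formed by three legs with $\ell$ vertices each, attached to a central vertex, and let all vertices be marked. Then $H$ is covered by two disjoint paths. A system of smaller weight has at most one component, so it misses a whole leg. Hence the two paths form an $s$-stable system if $4s<\ell$. Here the legs are separated by a single vertex.
\end{example}

\begin{proposition}\label{prop: stable}
Let $F$ be an $s$-stable system with $\wt(F)\ge3$. Then there are disjoint sets $E_1,\ldots,E_m\subseteq W$ of size $s$, with $m\ge\max\{2,\wt(F)/4\}$, such that every $I\subseteq\{1,\ldots,m\}$ is selected by a set $X\subseteq V(H)$ with
\[
|\partial_HX|\le 3|W|\,\frac{1+\log s}{s}.
\]
\end{proposition}

The rest of the section is devoted to the proof. We fix $F$ as in the statement, with $p$ paths and $q$ cycles. Deleting a component lowers the weight, so every component of $F$ has more than $4s$ marked vertices.

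Put $m=\max\{2p,q\}$. Then $m\ge2$, because $\wt(F)\ge3$, and $\wt(F)\le\frac32m+2m\le4m$. We define vertices $e_1,\ldots,e_m$ and systems $F_1,\ldots,F_m$ as follows.
\begin{itemize}
\item[\textbf{Case 1.}] If $2p\ge q$, the vertices $e_i$ are the ends of the paths of $F$, and $F_i=F$.
\item[\textbf{Case 2.}] If $2p<q$, then $e_i$ is a vertex of the $i$-th cycle of $F$, and $F_i$ is obtained from $F$ by deleting one edge at $e_i$.
\end{itemize}
In both cases $e_i$ is an end of a path of $F_i$, and $\wt(F_i)\le\wt(F)+1$. Let $T_i$ be the shortest subpath of $F_i$ that starts at $e_i$ and has $s$ marked vertices, and let $E_i$ be the set of these marked vertices. The paths $T_i$ are disjoint.

\subsection{Moving an end}

A \textit{state} is a pair $(F',x)$, where $F'$ is a system and $x$ is an end of one of its paths. We call this vertex and this path \textit{active}. We allow three kinds of moves.
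\begin{enumerate}
\item \textit{Extension.} If $u\notin V(F')$ is a neighbor of $x$ in $H$, add the vertex $u$ and the edge $xu$. The vertex $u$ becomes active.
\item \textit{Rotation.} Let $u$ be an interior vertex of a path of $F'$, such that $xu$ is an edge of $H$ but not of $F'$. Add $xu$, and delete an edge $uy$ of $F'$ so that no new cycle is created. The vertex $y$ becomes active. We call $u$ the \textit{pivot}.
\item \textit{Retreat.} If $x$ has a neighbor $y$ in $F'$, delete $x$. The vertex $y$ becomes active.
\end{enumerate}
In a rotation a suitable edge $uy$ always exists. If $u$ is on the active path, we take the edge that leads towards $x$, and otherwise both edges at $u$ work.

A \textit{play from $i$} is a finite sequence of moves starting at $(F_i,e_i)$. Its \textit{cost} is the number of retreats in which the deleted vertex is marked. Moves change neither the cycles nor the number of paths. We will repeatedly use the following consequence of the definitions.
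\begin{equation}\label{eq: trace}
\parbox{0.85\textwidth}{\textit{If a play ends at $(F',x)$, then every vertex that was added or deleted has been active, and every edge of $F$ that is missing from $F'$ has an endpoint that has been active.}}
\end{equation}
Here the initial and final states are included.

\begin{lemma}\label{lem: plays}
Consider a play from $i$ of cost at most $2s$, ending at $(F',x)$. Then:
\begin{enumerate}
\item the active path has more than $2s$ marked vertices;
\item no neighbor of $x$ in $H$ lies on a cycle of $F'$;
\item the ends of paths of $F_i$ other than $e_i$ have never been active, and they are ends of paths of $F'$;
\item $x\notin T_j$ for all $j\ne i$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\wt(F')=\wt(F_i)\le\wt(F)+1$ and $\|F'\|\ge\|F\|-2s$. Deleting the active path lowers the weight by $3$, so (1) follows from stability. If $x$ had a neighbor on a cycle, we could open the cycle there and append it to the active path. This lowers the weight by $2$ and loses no vertex, which proves (2).

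By (1), the active vertex has degree exactly $1$ in every state of the play. A vertex that becomes active through a rotation or a retreat thus had degree $2$ just before, and one that becomes active through an extension was not in the system. A move only changes the degrees of the old and the new active vertices. This proves (3).

In Case 2 the path $T_j$ lies on a cycle of $F'$, so (4) is clear. In Case 1, suppose that (4) fails, and consider the first move after which the active vertex $y$ lies in $T_j$. Let $(F'',z)$ be the state before this move. By \eqref{eq: trace} and (3), $T_j$ is a subpath of $F''$ and $e_j$ is an end of a path of $F''$. In particular, the move is not an extension.

If the move is a retreat, or a rotation with pivot outside $T_j$, then it deletes no edge of $T_j$. The new active path is then the part of $T_j$ between $y$ and $e_j$, and this contradicts (1). So the move is a rotation with pivot $u\in T_j$. Instead of performing it, delete from $F''$ the vertices of $T_j$ that precede $u$, and add the edge $zu$. This either joins two paths or closes a path into a cycle. Since $\wt(F'')=\wt(F)$ in Case 1, we get a system of weight less than $\wt(F)$ with at least $\|F\|-3s$ marked vertices. This contradicts stability.
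\end{proof}

\subsection{The set of reachable vertices}

Fix $I\subseteq\{1,\ldots,m\}$. For $0\le t\le2s$, let $R_t$ be the set of vertices that are active at the end of some play of cost at most $t$ from some $i\in I$. These sets increase with $t$. By retreating along $T_i$, we see that $T_i\subseteq R_s$ for $i\in I$. Together with Lemma \ref{lem: plays}(4), this shows that $R_t$ selects $I$ whenever $s\le t\le2s$.

An \textit{interval} of $R_t$ is a connected component of the subgraph of $F$ induced by $R_t\cap V(F)$. We denote by $\nu_t$ the number of intervals of $R_t$. The next lemma is P\'osa's argument \cite{Posa} in our setting.

\begin{lemma}\label{lem: Posa}
For $0\le t\le2s$ we have $|\partial_HR_t|\le2\nu_t+2p$.
\end{lemma}

\begin{proof}
It suffices to show that every $u\in\partial_HR_t$ is an end of a path of $F$, or is adjacent in $F$ to a vertex of $R_t$. Take a play of cost at most $t$ from an index in $I$, ending at a state $(F',x)$ with $x$ adjacent to $u$. We have $u\in V(F')$, since otherwise an extension would make $u$ active at no cost. Hence $u\in V(F)$, by \eqref{eq: trace}.

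Suppose that $u$ has two neighbors in $F$ and that neither is in $R_t$. By \eqref{eq: trace}, they are also its neighbors in $F'$. In particular $xu$ is not an edge of $F'$, and by Lemma \ref{lem: plays}(2), $u$ is an interior vertex of a path of $F'$. A rotation with pivot $u$ makes one of these two neighbors active at no cost, which is a contradiction.
\end{proof}

We now use retreats to show that intervals grow at least at unit speed.

\begin{lemma}\label{lem: intervals}
Let $s\le t\le2s$ and $0\le a<s$ be integers. If an interval $J$ of $R_t$ meets $R_{t-a}$, then $\|J\|>a$.
\end{lemma}

\begin{proof}
Suppose that $\|J\|\le a$. Then $J$ contains no $e_i$ with $i\in I$, because it would contain $T_i$. By Lemma \ref{lem: plays}(3), it contains no other end of a path of $F$. Since the components of $F$ have more than $4s$ marked vertices, $J$ is the interior of a subpath $\overline J$ of $F$, whose two ends $u,u'$ do not belong to $R_t$.

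Take a play of cost at most $t-a$ from an index in $I$ that reaches $J$, and stop it the first time that the active vertex $y$ lies in $J$. This is not the initial state. Before the last move no vertex of $\overline J$ had been active, so by \eqref{eq: trace} the whole path $\overline J$ was contained in the system. The last move deletes at most one edge, and no vertex of $\overline J$. Hence the part of $\overline J$ between $y$ and one of its ends, say $u$, is still present. As $y$ is active, we can retreat along this part until $u$ becomes active, at an additional cost of at most $\|J\|\le a$. Thus $u\in R_t$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop: stable}]
Let $s\le t<2s$. For $x\in R_t\cap V(F)$, denote by $J_t(x)$ the interval of $R_t$ that contains $x$. By Lemma \ref{lem: intervals} with $a=0$, every interval has a marked vertex, so that
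\[
\nu_t=\sum_{x\in R_t\cap V(F)\cap W}\frac1{\|J_t(x)\|}.
\]
Fix $x$, and let $t_0\ge s$ be minimal with $x\in R_{t_0}$. Lemma \ref{lem: intervals} gives $\|J_t(x)\|\ge t-t_0+1$ for $t_0\le t<2s$. Therefore
\[
\sum_{t=s}^{2s-1}\nu_t\le|W|\sum_{j=1}^s\frac1j\le|W|(1+\log s).
\]
Choose $t$ in this range with $\nu_t\le|W|(1+\log s)/s$, and put $X=R_t$. Since $p\le|W|/(4s)$, Lemma \ref{lem: Posa} gives the required bound.
\end{proof}

\section{From many paths to one cycle}\label{sec: patching}

We now return to the vertex-transitive graph $\Gamma$, and combine the results of the two previous sections.

\begin{thm}\label{thm: patching}
There is an absolute constant $\kappa$ such that, for any $k$ disjoint paths in $\Gamma$, some cycle of $\Gamma$ contains all but at most $\kappa n\big((k+\Delta)/n\big)^{1/40}$ of their vertices.
\end{thm}

Throughout this section we put
\[
\omega\coloneqq\frac n{k+\Delta}\le\theta,\qquad M\coloneqq\lceil\omega^{1/40}\rceil,\qquad D\coloneqq\min\{\Delta,\lceil\theta^4\rceil\}.
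\]
We may assume that $\omega$ is larger than a suitable absolute constant $\omega_0$. Indeed, if $\omega\le\omega_0$ then any cycle works, provided that $\kappa\ge\omega_0^{1/40}$. Our goal is to find a cycle for which the number of omitted vertices is $\lesssim n/M$.

By Lemma \ref{lem: growth} and the equality $b(\Delta)=\Delta\theta$, we have
\begin{align}
b(r)&\gtrsim r^{5/4}&&\text{for }1\le r\le D,\label{eq: fast}\\
b(r)&\gtrsim r\theta&&\text{for }D\le r\le\Delta,\label{eq: slow}\\
b(r)&\le 3r\theta&&\text{for }r\ge1.\label{eq: upper}
\end{align}
In particular $b(D)\gtrsim D\omega$ and $b(3D)\lesssim b(D)$.

\subsection{One cycle in each cell}

We first treat regions that are not much larger than a ball of radius $D$.

\begin{lemma}\label{lem: cell}
Let $U\subseteq V$ be connected, and suppose that $\Omega=U^{+4D}$ satisfies $|\Omega|\le12MD\theta$. Consider $k'$ disjoint paths inside $\Omega$, and let $W$ be the set of their vertices that lie in $U$. Then there is a subgraph $C$ inside $\Omega$, which is empty or a cycle, with
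\[
|W\setminus V(C)|\lesssim M\,|\Omega|^{19/20}(k')^{1/20}.
\]
\end{lemma}

\begin{proof}
We work in the graph $H$ induced by $\Omega$, with marked set $W$. Let $F$ be an $s$-stable system of weight $j\ge3$, and put $\ell=|\Omega|/j$, so that $\ell\ge1/3$. We claim that
\begin{equation}\label{eq: bound on s}
s\lesssim M\ell^{19/20}.
\end{equation}
Let $E_1,\ldots,E_m\subseteq W\subseteq U$ be given by Proposition \ref{prop: stable}. Since $1+\log s\le10s^{1/10}$, every $I$ is selected by a set $X\subseteq\Omega$ with
\begin{equation}\label{eq: small cut}
|\partial_\Omega X|\le30\,|\Omega|\,s^{-9/10}.
\end{equation}

Suppose first that $16\ell\le b(D)$. Let $r\ge1$ be minimal with $b(r)\ge16\ell$. Then $r\le D$, and $r\lesssim\ell^{4/5}$ by \eqref{eq: fast}. As $m\ge j/4$, we have $m\,b(r)\ge4|\Omega|$. Comparing Lemma \ref{lem: many terminals} with \eqref{eq: small cut}, we get $js/r\lesssim|\Omega|s^{-9/10}$. Hence $s^{19/10}\lesssim\ell r\lesssim\ell^{9/5}$, and so $s\lesssim\ell^{18/19}\lesssim\ell^{19/20}$.

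Suppose now that $16\ell>b(D)$. A set that selects $\{1\}$ contains $E_1$ and avoids $E_2$. Comparing Lemma \ref{lem: two terminals} for the radius $D$ with \eqref{eq: small cut}, we get
\[
\min\{s,b(D)\}\,s^{9/10}\lesssim D\,|\Omega|\lesssim M\,b(D)^{9/5},
\]
where the last step uses \eqref{eq: fast} and \eqref{eq: slow}. If $s>b(D)$, this gives $\omega\lesssim b(D)\lesssim M^{10}\lesssim\omega^{1/4}$, which is false for large $\omega$. So $s\le b(D)$, and we obtain $s\lesssim M\,b(D)^{18/19}\lesssim M\ell^{19/20}$. This proves \eqref{eq: bound on s}.

It follows that any system of weight $j\ge3$ can be replaced by one of smaller weight, in such a way that the number of marked vertices decreases by $\lesssim M(|\Omega|/j)^{19/20}$. Start with the given paths, which have weight $3k'$ and contain $W$, and repeat this operation until the weight is less than $3$. The final system is empty or a cycle. Each weight occurs at most once, so the total loss is
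\[
\lesssim M\sum_{j=1}^{3k'}\left(\frac{|\Omega|}{j}\right)^{19/20}\lesssim M\,|\Omega|^{19/20}(k')^{1/20}.\qedhere
\]
\end{proof}

\subsection{Gluing cycles}

Above the scale $D$ balls grow linearly, and the losses in the previous argument would no longer be summable. We use instead that two disjoint cycles can be merged along two disjoint paths between them.

\begin{lemma}\label{lem: gluing}
Let $R\ge D$ be an integer and let $K\ge 1$ satisfy
\[
b(50R)\le K\,b(D)\qquad\text{and}\qquad b(D)\ge10^5K^5D.
\]
Let $\mathcal C$ be a non-empty family of disjoint cycles, each of which has at least $b(D)$ vertices and has diameter at most $R$ in the metric of $\Gamma$. Then some cycle of $\Gamma$ contains all but at most $n/K$ of their vertices.
\end{lemma}

\begin{proof}
Write $b=b(D)$. We may assume that $\mathcal C$ is maximal among the families with the stated properties. Then every vertex $v$ is within distance $R$ of a member of $\mathcal C$. Indeed, otherwise we could add the image of a member under an automorphism that sends one of its vertices to $v$. Moreover, the members that meet a given ball of radius $40R$ have at most $Kb$ vertices in total, so there are at most $K$ of them.

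Partition the vertices of each member $C$ into at most $9K|V(C)|/b$ subpaths, each with at most $b/(4K)$ vertices. We call them the \textit{initial segments}.

\smallskip
\textit{The procedure.} We grow a cycle $Q$ that absorbs the members one at a time. At the start, $Q$ is any member, and this member counts as absorbed. At all times $Q$ is disjoint from the unabsorbed members, and the vertices of $Q$ and of these members are partitioned into subpaths called \textit{segments}.

A \textit{step with center $v$} uses two disjoint paths inside $B(v,8R)$, which both go from the same segment $S$ of $Q$ to the same segment $S'$ of an unabsorbed member. Their interiors are required to avoid $Q$ and all unabsorbed members. We delete the edges and vertices of $S$ strictly between the two attaching points, do the same in $S'$, and add the two paths. The result is the new cycle $Q$, and the member containing $S'$ is now absorbed. Each of $S$ and $S'$ is replaced by its two remaining pieces. The interiors of the two paths, when non-empty, become new segments, which we call \textit{links}.

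A step with center $v$ absorbs a new member that meets $B(v,8R)$. Hence
\begin{equation}\label{eq: few steps}
\text{every ball of radius $32R$ contains the centers of at most $K$ steps.}
\end{equation}
A step deletes at most $b/(4K)$ vertices from the pieces of initial segments of a given member, and it can do so only if its center is within distance $8R$ of that member. By \eqref{eq: few steps}, each absorbed member always has at least $b/2$ vertices on $Q$. There are at most $n/b$ steps, so at most $(n/b)\cdot2b/(4K)\le n/K$ vertices are ever deleted from initial segments. It remains to prove that a step is possible as long as some member is unabsorbed.

\smallskip
\textit{Existence of a step.} Since $\Gamma$ is connected and every vertex is within distance $R$ of a member, there are an absorbed member $C$, an unabsorbed member $C'$ and a vertex $v\in C$ with $\dist(v,C')\le2R+1$. Put $U=B(v,4R)$ and $\Omega=B(v,8R)$. Then $U$ contains $C$ and $C'$, and $U^{+4D}\subseteq\Omega$.

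Let $A=V(C)\cap V(Q)$, and suppose that $Z$ meets all paths in $\Omega$ from $A$ to $C'$. We claim that $|Z|\ge b/(96KD)$. We may assume that $|Z|\le b/4$. Let $X$ be the set of vertices that can be reached from $A\setminus Z$ inside $\Omega\setminus Z$. Then $|U\cap X|\ge b/4$, the set $X$ avoids $C'$, and $\partial_\Omega X\subseteq Z$. As $b(3D)\le Kb$, the claim follows from Lemma \ref{lem: two terminals}.

By Menger's theorem, $\Omega$ contains at least $b/(96KD)>(13K^2)^2$ disjoint paths from $A$ to $C'$. After passing to subpaths, each of them goes from $Q$ to an unabsorbed member, and its interior avoids $Q$ and all unabsorbed members.

Finally, we count the segments that meet $\Omega$. Each one is a piece of an initial segment of a member that meets $\Omega$, or a piece of a link created by a step with center in $B(v,16R)$. There are at most $9K^2$ such initial segments and at most $2K$ such links. All of them lie in $B(v,24R)$, so they can only have been split by steps with center in $B(v,32R)$. By \eqref{eq: few steps}, this has produced at most $2K$ additional pieces. Hence at most $13K^2$ segments meet $\Omega$. Two of our paths must then join the same pair of segments, and they define a step with center $v$.
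\end{proof}

\subsection{Decomposition into cells}

We obtain the cells as Voronoi regions with random shifts, as in \cite{MPX}.

\begin{proof}[Proof of Theorem \ref{thm: patching}]
Put $\rho=MD$. If $\Delta\le\rho$, then $n\le MD\theta$ and we can apply Lemma \ref{lem: cell} with $U=V$. The number of omitted vertices is $\lesssim Mn\omega^{-1/20}\lesssim n/M$, as required. (If the lemma returns the empty graph, any cycle works.)

Suppose from now on that $\Delta>\rho$. In particular $D=\lceil\theta^4\rceil\ge\omega$. Choose a maximal family $x_1,\ldots,x_N$ of vertices at pairwise distances greater than $2\rho$. Every vertex is within distance $2\rho$ of one of them, and the balls $B(x_i,\rho)$ are disjoint. By \eqref{eq: slow} and \eqref{eq: upper},
\begin{equation}\label{eq: number of cells}
N\le\frac n{b(\rho)}\lesssim\frac n{M\,b(D)},
\end{equation}
and any ball of radius $4\rho$ contains at most $b(5\rho)/b(\rho)\lesssim1$ of the $x_i$.

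Let $\xi_1,\ldots,\xi_N$ be independent and uniform in $[0,\rho]$. Put $f_i(v)=\dist(v,x_i)+\xi_i$, and define
\[
U_i\coloneqq\{v\in V\mid f_i(v)+8D<f_j(v)\text{ for all }j\ne i\},\qquad\Omega_i\coloneqq U_i^{+4D}.
\]
A geodesic from a vertex of $U_i$ to $x_i$ stays in $U_i$, so $U_i$ is empty or connected. On $\Omega_i$ we have $f_i<f_j$ for all $j\ne i$, so the sets $\Omega_i$ are disjoint. We have $\min_jf_j\le3\rho$ everywhere, and we may assume that $M\ge8$. Hence $\Omega_i\subseteq B(x_i,4\rho)$, and $|\Omega_i|\le12MD\theta$ by \eqref{eq: upper}.

If a vertex $v$ belongs to no $U_i$, then $|f_i(v)-f_j(v)|\le8D$ for two distinct $x_i,x_j\in B(v,4\rho)$. For each pair this has probability at most $16/M$. We can therefore fix the $\xi_i$ so that the number of vertices outside $\bigcup_iU_i$ is $\lesssim n/M$.

Cut the given paths into at most $k+n/D\le2n/\omega$ subpaths with at most $D$ vertices. Let $k_i$ be the number of those that meet $U_i$. They are contained in $\Omega_i$, so $\sum_ik_i\le2n/\omega$. Apply Lemma \ref{lem: cell} to them, for each non-empty $U_i$. We obtain disjoint cycles of diameter at most $8\rho$, and by H\"older's inequality the number of vertices lost in this operation is
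\[
\lesssim M\sum_i|\Omega_i|^{19/20}k_i^{1/20}\le M\,n^{19/20}\left(\frac{2n}\omega\right)^{1/20}\lesssim\frac nM.
\]
Discard the cycles with fewer than $b(D)$ vertices. By \eqref{eq: number of cells}, the loss is again $\lesssim n/M$. If no cycle remains, then any cycle of $\Gamma$ satisfies the conclusion.

Otherwise, put $R=8\rho$ and $K=\max\{M,\,b(50R)/b(D)\}$. By \eqref{eq: slow} and \eqref{eq: upper} we have $K\lesssim M\lesssim\omega^{1/40}$ and $b(D)/D\gtrsim\omega$. For large $\omega$, Lemma \ref{lem: gluing} thus applies. It merges the remaining cycles with a further loss of at most $n/M$ vertices.
\end{proof}

\section{Long cycles}\label{sec: long cycles}

In order to apply Theorem \ref{thm: patching}, we need to cover many vertices by few disjoint paths. In Subsection \ref{subsec: linear} we do this for arbitrary vertex-transitive graphs, and in Subsection \ref{subsec: almost spanning} we obtain much better covers when the degree or the girth is large.

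\subsection{Cycles of linear length}\label{subsec: linear}

We give two constructions. The first one is useful when balls grow quickly. It relies on depth-first search, a standard way of finding long paths in expanding graphs (see for instance \cite{BKS}).

\begin{lemma}\label{lem: paths fast}
For every $r\ge1$, there are disjoint paths in $\Gamma$, each with at least $b(r)/(32r)$ vertices, which cover at least $n/(8r)$ vertices.
\end{lemma}

\begin{proof}
Let $Z_0$ be the set of vertices covered by a maximal family of such paths. Every path of $\Gamma-Z_0$ has fewer than $b(r)/(32r)$ vertices. Run a depth-first search on $\Gamma-Z_0$, and list the vertices in the order in which they are discovered. Every edge joins a vertex to one of its descendants in the search forest, and the descendants of a vertex come immediately after it in the list.

Cut the list into at most $4n/b(r)$ consecutive blocks, each with at most $b(r)/2$ vertices. Let $Z_1$ consist of the first vertex of each block and all its ancestors. A vertex and its ancestors form a path, so $|Z_1|\le n/(8r)$. If an edge joins $x$ to a vertex $y$ in a later block, then $x$ is an ancestor of the first vertex of that block, and so $x\in Z_1$.

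Put $Z=Z_0\cup Z_1$. We have shown that each component of $\Gamma-Z$ has at most $b(r)/2$ vertices. Hence, for every $x\in V$, the geodesic $\gamma_{x,r}$ meets $Z$ with probability at least $1/2$. By \eqref{eq: congestion} we get $|Z|\ge n/(4r)$, and so $|Z_0|\ge n/(8r)$.
\end{proof}

The second construction is useful when balls grow slowly.

\begin{lemma}\label{lem: paths slow}
Let $r\ge1$ with $4r<\Delta$. Then there are disjoint paths in $\Gamma$, each with at least $r$ vertices, which cover at least $n\,b(r)/(20\,b(4r))$ vertices.
\end{lemma}

\begin{proof}
Two balls of radius $2r$ whose centers are at distance $4r+1$ are disjoint and lie in a ball of radius $5r$. Thus $b(5r)\ge2b(2r)$.

Fix $o\in V$, and suppose that $Z$ meets all paths from $B(o,r)$ to the sphere of radius $2r$ around $o$. For $x\in B(o,r)$, the geodesic $\gamma_{x,5r}$ ends outside $B(o,2r)$ with probability at least $1/2$, and in that case it meets $Z$. By \eqref{eq: congestion}, $|Z|\ge b(r)/(20r)$. Menger's theorem gives at least $b(r)/(20r)$ disjoint paths from $B(o,r)$ to this sphere. When stopped at their first visit to the sphere, they lie in $B(o,2r)$ and have at least $r$ vertices each.

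A maximal family of disjoint balls of radius $2r$ has at least $n/b(4r)$ members. We take the above paths in each of them.
\end{proof}

\begin{thm}\label{thm: linear}
There is an absolute constant $c>0$ such that $\cir(\Gamma)\ge cn$.
\end{thm}

\begin{proof}
Let $\kappa$ be as in Theorem \ref{thm: patching}, and put $\beta=4^{-200}/20$. Fix an absolute constant $R=16^j$, with $j\ge1$ so large that
\[
\kappa\,(33R^{-99})^{1/40}\le\frac1{16R}\qquad\text{and}\qquad\kappa\,(2R^{-1/2})^{1/40}\le\frac\beta2.
\]
If $\Delta\ge R^{-100}n$, we conclude by \eqref{eq: diameter}. Assume then that $\Delta<R^{-100}n$, so that in particular $n>R^{100}$.

Suppose first that $b(R)\ge R^{100}$. Lemma \ref{lem: paths fast} gives at most $32R^{-99}n$ disjoint paths that cover at least $n/(8R)$ vertices. By Theorem \ref{thm: patching}, $\cir(\Gamma)\ge n/(16R)$.

Suppose now that $b(R)<R^{100}$. Then $b(R)<n$, and so $R<\Delta$. The product of the $j$ ratios $b(4r)/b(r)$, for $r=4^j,4^{j+1},\ldots,4^{2j-1}$, is less than $R^{100}=4^{200j}$. Hence $b(4r)\le4^{200}b(r)$ for some $r$ with $R^{1/2}\le r\le R/4$. Lemma \ref{lem: paths slow} gives at most $R^{-1/2}n$ disjoint paths that cover at least $\beta n$ vertices. By Theorem \ref{thm: patching}, $\cir(\Gamma)\ge\beta n/2$.
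\end{proof}

\subsection{Large degree and large girth}\label{subsec: almost spanning}

It is well known that regular graphs of large degree can be covered by few disjoint paths \cite{Alon,FRS}. We include the short proof of a weak bound, which is enough for us.

\begin{lemma}\label{lem: path cover}
The vertices of a $d$-regular graph on $n$ vertices, with $d\ge1$, can be covered by $k\lesssim nd^{-1/3}$ disjoint paths.
\end{lemma}

\begin{proof}
Put $t=\lceil d^{1/3}\rceil$ and $\mu=d/t$. Color the vertices independently and uniformly with the colors $1,\ldots,t$. Keep the edges between consecutive colors, and orient them towards the larger color. The expected number of arcs is $n\mu(1-1/t)$. Given the color of a vertex, its out-degree is zero or is binomial with mean $\mu$, so its expected excess over $\mu$ is at most $\sqrt\mu$. The same holds for its in-degree.

Give each arc the weight $1/\mu$, and then lower the weights just enough for the incoming and the outgoing weight of each vertex to be at most $1$. For some coloring, the remaining weight is at least $n(1-1/t-2/\sqrt\mu)$. View the arcs as the edges of a bipartite graph between tails and heads. We obtain a set of at least this many arcs, in which no two have the same tail or the same head. Since colors increase along arcs, they form a cover of the vertices by at most $n(1/t+2/\sqrt\mu)\lesssim nd^{-1/3}$ disjoint paths.
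\end{proof}

\begin{thm}\label{thm: almost spanning}
If $\Gamma$ has degree $d$ and girth $g$, then
\[
n-\cir(\Gamma)\lesssim n\min\{d^{-1/120},\,g^{-1/40}\}.
\]
\end{thm}

\begin{proof}
Lemma \ref{lem: growth} with $r=1$ gives $\Delta\le3n/d$. The bound in terms of $d$ then follows from Lemma \ref{lem: path cover} and Theorem \ref{thm: patching}.

For the bound in terms of $g$ we may assume that $d\ge3$, since otherwise $\Gamma$ is a cycle. For $r=\lfloor(g-1)/2\rfloor$ we have $b(r)\ge2^r$, so Lemma \ref{lem: growth} gives $\Delta\le3r2^{-r}n\lesssim n/g$. Moreover, $\Gamma$ has a $2$-factor. This is Petersen's theorem if $d$ is even; if $d$ is odd, then $n$ is even and we first remove a perfect matching. The $2$-factor has at most $n/g$ cycles. We delete one edge from each of them and apply Theorem \ref{thm: patching}.
\end{proof}

\subsection{The Traveling Salesperson Problem}

Denote by $\TS(\Gamma)$ the minimal number of steps of a closed walk that visits all vertices of $\Gamma$. The number of repetitions in such a walk and the number of vertices missed by a longest cycle control each other, up to a term involving the diameter.

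\begin{corollary}\label{cor: TSP}
If $\TS(\Gamma)=n+t$, then
\[
t\le n-\cir(\Gamma)\le\kappa\,n\left(\frac{t+1+\Delta}n\right)^{1/40}.
\]
\end{corollary}

\begin{proof}
Attach the vertices outside a longest cycle to this cycle by a forest, and traverse each edge of the forest twice. This shows that $\TS(\Gamma)\le2n-\cir(\Gamma)$, which is the first inequality. For the second one, note that an optimal walk has $t+1$ steps that arrive at an already visited vertex, and that its last step is one of them. The maximal runs of consecutive first visits thus form at most $t+1$ disjoint paths that cover $V$. We conclude by Theorem \ref{thm: patching}.
\end{proof}

Suppose that $\Gamma$ is a Cayley graph of a group $G$. By the formula for the word length in a wreath product \cite{Parry}, the diameter of the lamplighter group $\Z/2\Z\wr G$ with respect to the associated standard generators differs from $n+\TS(\Gamma)$ by at most $\Delta$. Along a sequence with $\Delta=o(n)$, this diameter is therefore $(2+o(1))n$ if and only if $\cir(\Gamma)=(1-o(1))n$.

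\subsection{Remarks}

Our method abandons vertices, so it does not produce Hamiltonian paths. It also leaves Babai's conjecture undecided for graphs of bounded degree and bounded girth. For graphs of diameter $o(n)$, Theorem \ref{thm: patching} shows that the existence of almost spanning cycles is equivalent to a positive answer to the following question.

\begin{question}
Can the vertices of every connected vertex-transitive graph on $n$ vertices be covered by $o(n)$ disjoint paths?
\end{question}

The term $\Delta$ in Theorem \ref{thm: patching} reflects the fact that both rotations and gluing need many disjoint paths between distant sets. For graphs of bounded thickness, we have only used the bound \eqref{eq: diameter}.

\begin{question}
Does Theorem \ref{thm: patching} remain true, possibly with a smaller exponent, when $k+\Delta$ is replaced by $k$?
\end{question}

\end{document}
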